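\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\pa}{\partial}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\ls}{\lesssim}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\sA}{\mathscr A}
\newcommand{\sR}{\mathscr R}
\newcommand{\sS}{\mathscr S}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fB}{\mathfrak B}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\sfU}{\mathsf U}
\newcommand{\sfD}{\mathsf D}
\allowdisplaybreaks

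\begin{document}
\title[SMCF in the critical Sobolev space]{Global regularity in the critical Sobolev space of the skew mean curvature flow in $\R^d$: $d\ge2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the skew mean curvature flow of $d$-dimensional submanifolds of $\R^{d+2}$ is globally regular when the second derivatives of a nearly isometric initial immersion are small in $\dot H^{d/2-1}$. This holds for every $d\ge2$. Earlier results at the scaling exponent required $d\ge3$ and smallness in the smaller space $\dot B^{d/2-1}_{2,1}$. We also construct global solutions for all small rough data. For $d\ge3$ we show that the solution map is continuous in $H^{d/2+1}$ and Lipschitz in $L^2$, uniformly in time. The proof uses harmonic coordinates and the Coulomb gauge. All space-time bounds come from one interaction Morawetz identity, and the metric is controlled through a frequency-dependent splitting of the tangent frame that preserves the Jacobian structure of the curvature.
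\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The skew mean curvature flow (SMCF) moves an oriented submanifold of codimension two with velocity equal to its mean curvature vector, turned by a right angle in the normal plane. For curves it is the vortex filament equation. In higher dimensions it arises as a model for concentrated vorticity \cite{Je,Sh,Kh}, and it is the Hamiltonian flow of the volume \cite{HV}.

For immersions $F(t):\R^d\to\R^{d+2}$ with induced metric $g$, mean curvature vector $\mathbf H$ and normal rotation $J$, the equation is
\begin{equation}\label{SMCF}
(\pa_tF)^\perp=J\mathbf H,\qquad F(0)=F_0 .
\end{equation}
The scaling $F\mapsto r^{-1}F(r^2t,rx)$ preserves both the equation and the norm of $\pa^2F$ in $\dot H^{d/2-1}$.

Smooth local solutions on compact manifolds are due to Song and Sun \cite{SS} and Song \cite{So}. Li \cite{Li1,Li2} obtained global solutions for regular perturbations of planes. Huang and Tataru \cite{HT1,HT2,HT3} proved local well-posedness for all $d\ge2$ when the second fundamental form $\lambda$ lies in $H^s$, $s>d/2$. Huang, Li and Tataru \cite{HLT} proved small data global regularity for $d\ge4$, at a regularity above scaling. The scaling exponent was reached by Lai, Shao, Zhang and Zhou \cite{LSZZ} for $d\ge5$, and then by Shao, Zhang and Zhou \cite{SZZ} for $d\ge3$. Both papers assume that the data are small in $\dot B^{d/2-1}_{2,1}$.

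For general cubic quasilinear Schr\"odinger equations, Ifrim and Tataru \cite{IT} proved small data global well-posedness for $d\ge2$, half a derivative above scaling (under a conservative condition when $d=2$). For Schr\"odinger maps, the semilinear relative of \eqref{SMCF}, Bejenaru, Ionescu, Kenig and Tataru \cite{BIKT} proved small data global regularity in the critical Sobolev space for all $d\ge2$.

We prove the corresponding statement for the SMCF. The precise result is Theorem~\ref{main}. It says that for every $d\ge2$ the condition
\begin{equation}\label{small}
\|g_0-I\|_{L^\infty}+\|\pa^2F_0\|_{\dot H^{d/2-1}}\le\eps\ll1
\end{equation}
yields a global solution, which satisfies the same bound up to a constant and is smooth for smooth data. This improves \cite{SZZ} in two ways: the Besov norm is replaced by the Sobolev norm, and surfaces in $\R^4$ are included. For instance, a smooth decaying graph over $\R^2$ with small slope and small total curvature $\int|\lambda|^2$ never becomes singular. For $d\ge3$ we also obtain well-posedness in the sense of Hadamard. For $d=2$ we do \emph{not} prove uniqueness or continuous dependence for rough solutions; see Remark~\ref{rem}.

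As in \cite{IT,LSZZ,SZZ}, the space-time bounds come from the balance laws for mass and momentum. We use the interaction Morawetz identity \cite{CKSTT,CGT,PV} in place of the div-curl lemma of \cite{LSZZ,SZZ}. There are two main difficulties.

The first is that for $d=2$ the identity does not control a wave $v$ in $L^4_{t,x}$. It only gives $|v|^2\in L^2_t\dot H^{1/2}_x$. Following an idea of \cite{IT}, we treat the conservative self-interactions separately: the real drift and the real potential stay in the linear operator. Each remaining term in the balance laws then contains a derivative of a Hermitian product, and can be estimated by the duality between $\dot H^{1/2}$ and $\dot H^{-1/2}$. This is possible because our Morawetz weights are multipliers of $\dot H^{1/2}$. The derivative comes from the divergence structure of $\lambda\wedge\bar\lambda$. Both this structure and the double divergence structure of its real part were exploited in \cite{SZZ}.

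The second difficulty is to show that $\pa g$ is integrable along a wave of frequency $2^k$, with only square summability of the data. For $d=2$ the approximate divergence structure loses a logarithm here, because of its quartic errors. We use instead the exact Jacobian structure of the curvature, in the tradition of \cite{We,CLMS,MS}. The new point is to subtract from the tangent frame a normal field carrying the frequencies near $2^k$. The Jacobians of the modified frame obey pointwise bounds that are quadratic in the other frequencies of $\lambda$, and the remainder is explicit and Hermitian.

Differences of solutions are estimated through the scalar equation for the normal variation, which was used for the local theory in \cite{HT3}. We therefore never linearize the gauge system, and no heat gauge is needed.

Section~2 sets up the equations and states the theorem. Section~3 contains product estimates, and Section~4 formulates the bootstrap. Section~5 describes the structure of the curvature and the frequency-localized equation. Section~6 proves the Morawetz estimates and Section~7 the nonlinear estimates. Section~8 completes the proof.

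\section{The differentiated equations and the gauge}

\subsection{Compatibility conditions and evolution equations}
We use the notation of \cite{HT1,HT2}. Let $F_\alpha=\pa_\alpha F$, let $(\nu_1,\nu_2=J\nu_1)$ be an orthonormal normal frame, and set
\[
m=\nu_1+i\nu_2,\quad \lambda_{\alpha\beta}=\pa_\alpha F_\beta\cdot m,\quad \psi=g^{\alpha\beta}\lambda_{\alpha\beta},\quad A_\alpha=\pa_\alpha\nu_1\cdot\nu_2,\quad B=\pa_t\nu_1\cdot\nu_2 .
\]
With $D=\nabla+iA$, the structure and Codazzi equations are
\begin{equation}\label{struc}
\pa_\alpha F_\beta=\Gamma_{\alpha\beta}^\gamma F_\gamma+\re(\lambda_{\alpha\beta}\bar m),\quad (\pa_\alpha+iA_\alpha)m=-\lambda_\alpha^\gamma F_\gamma,\quad D_\alpha\lambda_{\beta\gamma}=D_\beta\lambda_{\alpha\gamma}.
\end{equation}

In schematic formulas we omit indices, constants and finite sums. The letter $\Gamma$ denotes a component of $\pa g$, $\Phi$ a smooth function of $g$, and $h$ a smooth function of $g$ vanishing at $I$. We regard $\lambda_\beta=\lambda_{\alpha\beta}dx^\alpha$ as a one-form, and $N$ denotes a component of some $\lambda_\beta\wedge\bar\lambda_\sigma$:
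\[
N=\lambda_{\alpha\beta}\bar\lambda_{\gamma\sigma}-\lambda_{\gamma\beta}\bar\lambda_{\alpha\sigma}.
\]
Up to sign, $\bar N$ has the same form. By the Gauss and Ricci equations, the Riemann tensor and $dA$ have the form $\Phi N$. So does
\[
2i\im(\psi\bar\lambda_{\alpha\beta})=g^{\gamma\sigma}\big[(\lambda_{\gamma\sigma}\bar\lambda_{\alpha\beta}-\lambda_{\alpha\sigma}\bar\lambda_{\gamma\beta})+(\lambda_{\sigma\alpha}\bar\lambda_{\beta\gamma}-\lambda_{\beta\alpha}\bar\lambda_{\sigma\gamma})\big].
\]

Under a normal variation $\pa_\tau F=\re(w\bar m)$ we have
\begin{equation}\label{var}
\pa_\tau g_{\alpha\beta}=-2\re(w\bar\lambda_{\alpha\beta}),\qquad D_\tau\lambda_{\alpha\beta}=D_\alpha D_\beta w-\lambda_\alpha^\gamma\re(w\bar\lambda_{\gamma\beta}).
\end{equation}
Write \eqref{SMCF} as $\pa_tF=\re(i\psi\bar m)+V^\gamma F_\gamma$, and put $D_t=\pa_t+iB-\mathcal L_V-iV^\gamma A_\gamma$, where $\mathcal L_V$ is the Lie derivative. By the Codazzi equation, $D_\alpha D_\beta\psi-D^\gamma D_\gamma\lambda_{\alpha\beta}$ is a curvature times $\lambda$. Hence \eqref{var} with $w=i\psi$ gives
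\begin{equation}\label{eqlam}
iD_t\lambda+D^\gamma D_\gamma\lambda=\Phi N\lambda,\qquad \pa_tg=\Phi N+\mathcal L_Vg .
\end{equation}
The connection satisfies $\pa_tA_\alpha-\pa_\alpha B=\re(\bar\lambda_\alpha^\gamma D_\gamma\psi)+\Phi VN$. By the Codazzi equation, this is
\begin{equation}\label{dtA}
\pa_tA_\alpha-\pa_\alpha B=\nabla_\gamma\re(\lambda_\alpha^\gamma\bar\psi)-\tfrac12\pa_\alpha|\psi|^2+\Phi VN .
\end{equation}
Finally, for a family of solutions depending on $\tau$, the normal variation $w=\pa_\tau F\cdot m$ satisfies $D_tw=D_\tau(i\psi)$. By \eqref{var} this is the linearized equation
\begin{equation}\label{lin}
iD_tw+D^\gamma D_\gamma w=-\lambda^{\alpha\beta}\re(w\bar\lambda_{\alpha\beta}).
\end{equation}

Fix an affine isometric embedding $\iota:\R^d\to\R^{d+2}$, and let $H^\infty=\bigcap_nH^n$. We need the following version of the smooth local theory of \cite{SS,So,HT3}. Its proof is recalled in Section~8.

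\begin{proposition}\label{local}
For every immersion $F_0\in\iota+H^\infty$, the equation $\pa_tF=J\mathbf H$ has a unique maximal solution $F\in\iota+C^\infty_tH^\infty$. Its norms on $[0,T]$ are controlled by $T$, the data and $\int_0^T\|\lambda\|_{L^\infty}^2dt$, and it extends beyond $T$ if this integral is finite. A $C^1$ curve of data whose solutions are bounded in $\iota+C([0,T];H^\infty)$ gives a $C^1$ curve of solutions.
\end{proposition}

\subsection{Harmonic coordinates and the Coulomb gauge}\label{gauge}
We use the elliptic gauge of \cite{HT1}, but with the flat divergence for $A$:
\begin{equation}\label{gaugecond}
\pa_\alpha\mathfrak g^{\alpha\beta}=0,\qquad \textstyle\sum_\alpha\pa_\alpha A_\alpha=0,\qquad\text{where }\mathfrak g=\sqrt{\det g}\,g^{-1}.
\end{equation}
For an immersion in $\iota+H^\infty$, the Lax--Milgram lemma and elliptic regularity give $y=x+\varphi$ with $\Delta_gy=0$ and $\pa\varphi\in H^\infty$. The function $\varphi$ is unique up to a constant and depends smoothly on $g$. If $\det\pa y$ never vanishes, then $y$ is a diffeomorphism, because $\pa y\to I$ at infinity. This condition is open. When it holds we pass to $F\circ y^{-1}$.

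If $d=2$, the form $*dy^1$ is closed and coclosed, and $*dy^1-dx^2\in L^2$. By uniqueness it equals $dy^2$. So the coordinates are conformal and $\mathfrak g=I$.

Given a frame with $\pa m\in H^\infty$, a rotation by an angle $\theta$ with $\Delta\theta=\sum\pa_\alpha A_\alpha$ gives the second condition in \eqref{gaugecond}. Along a smooth solution, $g-I$, $\lambda$, $A$, $\pa V$ and $\pa B$ are then continuous in $t$ with values in $H^\infty$. We use the remaining freedom, a time-dependent translation and phase, to make $V$ and $B$ vanish at infinity. For $d\ge3$ we take $\varphi\in L^{2d/(d-2)}$.

Let $\sR$ and $\pa^{-1}$ denote Fourier multipliers, smooth off the origin and homogeneous of degree $0$ and $-1$. Put $\sA=(\Gamma,A,V)$. Every immersion satisfies
\[
\Delta g_{\beta\gamma}=\pa_\beta(\Delta F\cdot F_\gamma)+\pa_\gamma(\Delta F\cdot F_\beta)+2\sum_\alpha(\pa_\beta F_\alpha\cdot\pa_\alpha F_\gamma-\pa_\alpha F_\alpha\cdot\pa_\beta F_\gamma).
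\]
In harmonic coordinates $g^{\alpha\beta}\pa_\alpha F_\beta$ is normal, so $\Delta F\cdot F_\gamma=h\Gamma$. Therefore
\begin{equation}\label{eqG}
\Gamma=\pa^{-1}(dF_\beta\wedge dF_\gamma)+\sR(h\Gamma),\qquad dF_\beta\wedge dF_\gamma=N+\Phi\Gamma\Gamma .
\end{equation}
Differentiating $\pa_\alpha\mathfrak g^{\alpha\gamma}=0$ in time gives $\pa_\alpha(\mathfrak g^{\alpha\beta}\pa_\beta V^\gamma)=\pa(\Phi N)$. Together with \eqref{dtA} and \eqref{gaugecond}, this yields
\begin{gather}
A=\pa^{-1}(d\nu_1\wedge d\nu_2),\qquad \pa A=\sR(\Phi N),\qquad \pa V=\sR(\Phi N+h\pa V),\label{eqAV}\\
B=\sR(\Phi\lambda\bar\lambda)+\pa^{-1}(\Phi\sA\lambda\bar\lambda).\label{eqB}
\end{gather}
The term $h\pa V$ is absent when $d=2$. We write $\sS=\sum_{n\ge0}(\sR h)^n$ for the Neumann series that solve \eqref{eqG} and \eqref{eqAV}.

\subsection{The main result}
Set $s_0=\frac d2-1$ and $s_1=\frac d2-\frac14$. Let $\cD(\eps)$ be the set of Lipschitz maps $F_0:\R^d\to\R^{d+2}$ satisfying \eqref{small}.

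\begin{theorem}\label{main}
Let $d\ge2$, and let $\eps>0$ be sufficiently small depending on $d$.

\emph{(i) Global regularity.} If $F_0\in\cD(\eps)\cap(\iota+H^\infty)$, the smooth solution of \eqref{SMCF} exists for all $t\in\R$. It admits the gauge \eqref{gaugecond} at all times, and in this gauge
\begin{gather}
\|g-I\|_{L^\infty_{t,x}}+\|\pa^2F\|_{L^\infty_t\dot H^{s_0}}\ls\eps,\label{m1}\\
\|\pa^2F\|_{L^\infty_t\dot H^{s_1}}\ls\|\pa^2F_0\|_{\dot H^{s_1}},\qquad \|\lambda\|_{L^4_tL^\infty_x}\ls\eps^{1/3}\|\pa^2F_0\|_{\dot H^{s_1}}^{2/3}.\label{m2}
\end{gather}

\emph{(ii) Rough data.} For every $F_0\in\cD(\eps)$ there is a locally uniform limit $F$ of smooth global solutions which satisfies \eqref{m1}, has $\pa_tF\in L^\infty_tL^{d,\infty}_x$, and solves the SMCF almost everywhere, with $F(0)$ a bi-Lipschitz reparametrization of $F_0$.

\emph{(iii) Well-posedness.} Let $d\ge3$. The solution map $S$ given by \emph{(i)} in the gauge \eqref{gaugecond} has a unique continuous extension
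\[
S:\cD(\eps)\cap(\iota+H^{d/2+1})\to\iota+C_b(\R;H^{d/2+1}).
\]
Its values are solutions as in \emph{(ii)}, and
\begin{equation}\label{lip}
\|S(F_0)-S(F_0')\|_{L^\infty_tL^2_x}\ls\|F_0-F_0'\|_{L^2}.
\end{equation}
\end{theorem}

\begin{remark}\label{rem}
By \eqref{struc}, the immersions given by the data of \cite{SZZ} belong to $\cD(C\eps)$. In (iii) we assume $F_0-\iota\in L^2$, with no restriction on its size, and rough solutions are unique as limits of smooth ones. The bound \eqref{lip} is in a different topology from the weak Lipschitz bounds of \cite{SZZ}, and we do not claim that it implies them. The term $\lambda\lambda\bar w$ in \eqref{lin} is not Hermitian, and we estimate it with an $L^4_{t,x}$ bound. This is why (iii) requires $d\ge3$. Uniqueness and continuous dependence at the critical regularity for $d=2$ are left open.
\end{remark}

\section{Notation and preliminaries}

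\subsection{Frequency decomposition}
Let $P_k$ be the usual Littlewood--Paley projections, with radial symbols supported in $2^{k-1}\le|\xi|\le2^{k+1}$. We write $f_k=P_kf$, $f_{\le k}=P_{\le k}f$ and $f^z=f(\cdot-z)$. Put $K_j(x)=2^{jd}\langle2^jx\rangle^{-10d}$. If $f$ has frequency $\ls2^j$, then $|f|^q\ls K_j*|f|^q$ for $q=1,2$.

As in \cite{Tao,IT}, $L(f_1,\dots,f_n)$ denotes an average of products $f_1^{z_1}\cdots f_n^{z_n}$ against a measure of bounded mass. In each slot occupied by a function of frequency $\sim2^k$, the measure decays rapidly at scale $2^{-k}$. For example, $\pa f_k=2^kL(f_k)$, $f_k=2^{-k}L(\pa f_k)$, and $[P_k,a]f_j=2^{-k}L(\pa a,f_j)$ if $|j-k|\ls1$.

\subsection{Product estimates}
Let
\[
\fM=L^\infty\cap\dot B^{d/2}_{2,\infty},\qquad \fB=\dot B^{s_0}_{2,\infty},
\]
where elements of $\fB$ are understood to be the sums of their dyadic pieces. The algebra $\fM$ is stable under smooth functions. It contains, with uniform bounds, all $\phi$ with $|\pa^n\phi(x)|\ls_n|x-z|^{-n}$ for $n\ge0$. Also $\|a_{\le k}\|_\fM\ls2^k\|a\|_\fB$. Bony's decomposition and Bernstein's inequality give
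\begin{align}
\|P_l(\phi f)\|_2&\ls\|\phi\|_\fM\sum_j2^{-\frac d2|l-j|}\|f_j\|_2,\label{P1}\\
\|P_l(af)\|_2&\ls2^l\|a\|_\fB\Big(\sum_{j\le l}2^{-\frac d2(l-j)}\|f_j\|_2+\sum_{j>l}2^{-s_0(j-l)}\|f_j\|_2\Big),\label{P2}\\
\|P_l(af)\|_2&\ls\|(a,f)\|_\fB\sum_{j\ge l-5}2^{-\frac d2(j-l)}2^j\|(a_j,f_j)\|_2 .\label{P3}
\end{align}
Thus $\fM$ multiplies $\dot B^s_{2,q}$ for $|s|<\frac d2$, and $\fB\cdot\dot H^s\subset\dot H^{s-1}$ for $-s_0<s<\frac d2$. We also use these bounds with one factor in $L^\infty_t$ and the other in $L^2_t$.

For Jacobians, we write the high-high terms as $d(f_j\,df'_j)$. With $\alpha_j=2^{s_0j}\|P_{[j-5,j+5]}(df,df')\|_2$ we obtain
\begin{equation}\label{jac}
2^{s_0l}\|P_l\pa^{-1}(df\wedge df')\|_2\ls\alpha_l\sum_{j\le l}2^{j-l}\alpha_j+\sum_{j>l}2^{(d-1)(l-j)}\alpha_j^2 .
\end{equation}

\subsection{Weighted spaces}
Pointwise bounds at $y\in\R^d$ will come from the weight $\mu=\mu_y=|x-y|^{\frac12-d}$ and the norms
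\[
\|f\|_{\cX_y}^2=\sum_j2^{-j/2}\|f_j\|_{L^2(\mu)}^2,\qquad \|f\|_{\cW^\theta_y}=\sum_j2^{\theta j}\|f_j\|_{L^1(\mu)},\quad\theta=\tfrac14,\tfrac12 .
\]

\begin{lemma}\label{weight}
The following hold uniformly in $y$.

\emph{(a)} $|f_j(y)|\ls2^{j/2}\|f_j\|_{L^1(\mu)}\ls2^{j/2}\|f\|_{L^1(\mu)}$, and $\|f\|_\cX\ls\|f\|_{\dot H^{(d-1)/2}}$.

\emph{(b)} $\sR$ is bounded on $\cX$ and $\cW^\theta$. Functions in $\fM$ multiply $\cX$ and $\cW^{1/4}$, and functions in $\dot B^{d/2}_{2,1}$ multiply $\cW^{1/2}$. Moreover $\|a_{\le k}f\|_{L^1(\mu)}\ls2^{k/2}\|a\|_\fB\|f\|_{\cW^{1/2}}$.

\emph{(c)} $\|\pa^{-1}(df\wedge df')\|_{\cW^{1/2}}\ls\|df\|_\cX\|df'\|_\cX$ and $\|\pa^{-1}(df\wedge df')\|_\cX\ls\|df\|_{\dot H^{s_0}}\|df'\|_\cX$.
\end{lemma}

\begin{proof}
We have $K_j*\mu\ls\min\{\mu,2^{(d-1/2)j}\}$ and $K_j(\cdot-y)\ls2^{j/2}\mu$. This gives (a), and shows that $P_j$ and $\sR P_j$ are bounded on $L^1(\mu)$ and $L^2(\mu)$.

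Let $\beta_l=2^{dl/2}\|\phi_l\|_2$, so that $\|\phi_l\|_\infty\ls\beta_l$. We claim that for $j\le l$,
\begin{equation}\label{w2}
\|P_j(\phi_lf)\|_{L^2(\mu)}\ls2^{\frac d2(j-l)}\beta_l\|f\|_{L^2(\mu)},\qquad \|\phi_lf_j\|_{L^1(\mu)}\ls2^{\frac12(j-l)}\beta_l\|f_j\|_{L^1(\mu)}.
\end{equation}
The first bound follows from $|P_j(\phi_lf)|^2\ls2^{jd}\|\phi_l\|_2^2\,K_j*|f|^2$. The second reduces to $K_j*(|\phi_l|\mu)\ls2^{(j-l)/2}\beta_l\mu$. To prove this, normalize $j=0$ and $y=0$. Splitting at $|x'|=2^{-l}$ shows that $\int|\phi_l|\mu\,dx'\ls2^{-l/2}\beta_l$. This handles the region $|x'|\le1$, where $K_0(x-x')\ls\mu(x)$. For $|x'|\ge1$, use $\mu(x')\ls\langle x-x'\rangle^d\mu(x)$ and Cauchy--Schwarz.

For (b), apply Bony's decomposition to $P_l(\phi f)$. Use \eqref{w2} for the high-high terms in $\cX$ and for the terms with $f$ at low frequency in $\cW^\theta$. In all other terms put $\phi$ in $L^\infty$. The $j$th term of the norm of $f$ then contributes to the $l$th term of the norm of $\phi f$ with the factor $2^{-|j-l|/4}$ in $\cX$. In $\cW^\theta$ the factor is $2^{-\theta(j-l)}$ for $j\ge l-5$, and $2^{-(1/2-\theta)(l-j)}\sum_{|l'-l|\le3}\beta_{l'}$ for $j<l-5$. These factors are summable under the stated assumptions. Next, \eqref{w2} with $\beta_l\ls2^l\|a\|_\fB$ gives $\|a_lf\|_{L^1(\mu)}\ls2^{l/2}\|a\|_\fB\|f\|_{\cW^{1/2}}$, and we sum over $l\le k$.

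For (c), again write the high-high terms as $d(f_j\,df'_j)$. In the first estimate, Cauchy--Schwarz gives a gain $2^{-|j-l|/4}$. Here $2^l$ is the output frequency, and $2^j$ is the lower or the common input frequency. The second estimate is proved like the multiplier bound on $\cX$, with $\phi=f$. Only the terms with $f$ at low frequency $2^j$ are different, and they gain $2^{j-l}$.
\end{proof}

\section{Frequency envelope formulation of the bootstrap}

\subsection{Frequency envelopes}
Consider a smooth solution on $[0,T]$ in the gauge \eqref{gaugecond}, with $\|\lambda(0)\|_{\dot H^{s_0}}\ls\eps$. Put $u^0=u^1=\lambda$. If $d\ge3$ we also allow a solution $u^2=w\in C_tH^\infty$ of \eqref{lin}, and set $s_2=0$. We discard functions with zero data. With $\delta=1/100$, define the envelopes \cite{Tao}
\[
e_k^i=2^{-s_ik}\sup_j2^{-\delta|j-k|}2^{s_ij}\|P_ju^i(0)\|_2,\qquad c_k=2^{s_0k}e^0_k .
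\]
Then $\|c\|_{\ell^2}\ls\eps$. A \emph{wave} $v_k$ is a scalar component of one of the functions $P_ku^i/e^i_k$.

\subsection{The bootstrap assumptions}
Let
\[
\kappa=\tfrac{3-d}2 ,\qquad\text{so that }|\kappa|<\tfrac d2\text{ and }\kappa+s_0=\tfrac12 .
\]
We choose, in this order, $\eps_1$ small, $C_0$ large, $C_*$ large and $\eps$ small. We assume the following on $[0,T]$, for all waves and all $z\in\R^d$, $r>0$:
\begin{gather}
\|g-I\|_{L^\infty_{t,x}}+\|(\Gamma,A,\lambda)\|_{L^\infty_t\dot H^{s_0}}\le\eps_1,\tag{BA0}\label{BA0}\\
\|v_k\|_{L^\infty_tL^2_x}\le C_*,\tag{BA1}\label{BA1}\\
\|\sA\|_{L^2_t\fM}\le1,\tag{BA2}\label{BA2}\\
\int_0^T\!\!\iint_{|x-y-z|\le r}|v_k(x)|^2|v_j'(y)|^2\le C_*2^{-k}\min\{r,2^{(d-1)j}r^d\},\quad k-j>C_0,\tag{BA3}\label{BA3}\\
\|v_k\overline{v_j'^z}\|_{L^2_t\dot H^\kappa}\le C_*2^{k/2}\langle2^kz\rangle,\quad|k-j|\le C_0.\tag{BA4}\label{BA4}
\end{gather}
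In Sections 4--7, constants in $\ls$ may depend on $C_0$ and $C_*$. The letter $C$ denotes constants independent of $C_*$.

The best constants in these bounds are finite and continuous in $T$. Indeed, the equation writes $\pa_tu^i$ as a derivative of an $L^2$ function plus an $L^{4/3}$ function. So $\|\pa_tu^i_k\|_2=O(2^{k/2})$ as $k\to-\infty$, while $e^i_k$ is bounded below by a multiple of $2^{\delta k}$ there. As $k\to\infty$ everything decays rapidly. Hence $\|\pa_tv_k\|_2$ and $2^k\|v_k\|_2$ are bounded uniformly in $k$. By Bernstein's inequality, so are the normalized time integrands in \eqref{BA3} and \eqref{BA4}. The same remarks show that \eqref{BA1}--\eqref{BA4} hold for small $T$.

Letting $r\to0$ in \eqref{BA3}, and summing \eqref{BA3} over dyadic $r$, we get for $k-j>C_0$
\begin{equation}\label{bil}
\|v_kv_j'^z\|_{L^2_{t,x}}\ls2^{\frac{d-1}2j-\frac k2},\qquad \iiint\frac{|v_k(x)|^2|v'_j(y)|^2}{|x-y-z|^{d-\frac12}}\ls2^{(d-\frac32)j-k}.
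\end{equation}
These products have frequency $\sim2^k$. Thus \eqref{BA4} holds, with another constant, whenever $|k-j|\le C$. For $d\ge3$ we have $\kappa\le0$, so \eqref{BA4} also gives
\begin{equation}\label{L4}
\|v_k\|_{L^4_{t,x}}^2\ls2^{s_0k}\qquad(d\ge3).
\end{equation}

\subsection{Norms for coefficients and sources}
Let $\rho_k$ be the sum of $|v_j|^2$ over all waves with $|j-k|\le5C_0$. Define
\begin{gather*}
[f]_k=\sup_z\iint|f(t,y+z)|\rho_k(t,y)\,dy\,dt,\qquad \|f\|_{\cB_k}=2^{k/2}\|f\|_{L^2_t\dot H^{-\kappa}},\\
\|f\|_{\cY_k}=\inf_{f=f^u+f^b}\big([f^u]_k+\|f^b\|_{\cB_k}\big),\qquad \|f\|_\cN=\int_0^T\sup_{\|\phi\|_\fM\le1}\Big|\int f\phi\,dx\Big|\,dt .
\end{gather*}
The superscripts refer to unbalanced and balanced interactions. All these norms are translation invariant and stable under multiplication by $L^\infty_t\fM$, and $\|f\|_\cN\le\|f\|_{L^1_{t,x}}$. By \eqref{BA4} and duality,
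\begin{equation}\label{key}
\|f\,v_j^{z}\,\overline{v_l'^{z'}}\|_\cN\ls\langle2^k(z-z')\rangle\|f\|_{\cY_k}\qquad\text{if }|j-k|,\,|l-k|\le5C_0 .
\end{equation}
We apply $[\,\cdot\,]_k$ also to weighted norms, viewed as functions of $(t,y)$. Then \eqref{bil} gives
\begin{equation}\label{wbil}
\big[\|\lambda_j\|_{L^2(\mu_y)}^2\big]_k\ls2^{\frac j2-k}c_j^2\qquad\text{if }|j-k|>6C_0 .
\end{equation}
Finally, since $\kappa+s_0=\frac12$,
\begin{equation}\label{easy}
\|f_{>k}\|_{\cB_k}+\|2^{-k}\pa f_{\le k}\|_{\cB_k}\ls\sup_l2^{s_0l}\|f_l\|_{L^2_{t,x}}.
\end{equation}

\section{Curvature structure and schematic form of the equations}

\subsection{Bounds at a fixed time}
\begin{lemma}\label{fixed}
Suppose that \eqref{gaugecond} and \eqref{BA0} hold at some time. Then, with constants depending only on $d$,
\begin{gather*}
\|(\pa F,m,\Phi)\|_\fM\ls1,\qquad \|\pa^2F\|_{\dot H^{s_i}}\ls\|\lambda\|_{\dot H^{s_i}}\quad(i=0,1),\\
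\|h\|_{\dot B^{d/2}_{2,1}}+\|(\Gamma,A)\|_{\dot B^{s_0}_{2,1}}+\|V\|_{\fB\cap L^{d,\infty}}\ls\|\lambda\|_{\dot H^{s_0}}^2 .
\end{gather*}
\end{lemma}
\begin{proof}
By \eqref{BA0}, $h$ is small in $\fM$. Let $q=\|\pa(\pa F,m)\|_{\dot H^{s_0}}$, which is finite. By \eqref{struc} and \eqref{P1}, $q\ls(1+q)\|(\lambda,\Gamma,A)\|_{\dot H^{s_0}}$, so $q\ls\|(\lambda,\Gamma,A)\|_{\dot H^{s_0}}$. Next, \eqref{jac} applied to \eqref{eqG} and \eqref{eqAV} gives $\|(\Gamma,A)\|_{\dot B^{s_0}_{2,1}}\ls q^2$. Hence $q\ls\|\lambda\|_{\dot H^{s_0}}$, and the bounds for $h$, $\Gamma$ and $A$ follow. Estimate \eqref{jac} also gives $\|\Gamma\|_{\dot H^{s_1}}\ls q\|\pa^2F\|_{\dot H^{s_1}}$, which we absorb in \eqref{struc}.

If $d\ge3$, then $\pa V=\sS\sR(\Phi N)$ is bounded in $\dot H^{s_0-1}$ by \eqref{P1} and \eqref{P2}. If $d=2$, then $V=\pa^{-1}(\Phi N)$ with $\|\Phi N\|_{L^1}\ls\|\lambda\|_2^2$.
\end{proof}

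Under the bootstrap assumptions $\|\lambda\|_{L^\infty_t\dot H^{s_0}}\ls\eps$. So $\sS$ is bounded on all the spaces in \eqref{P1} and in Lemma~\ref{weight}(b).

\subsection{Derivative structure in the curvature}
Put $\chi_j=\Delta^{-1}P_j\sum_\alpha\lambda_{\alpha\alpha}$. The Codazzi equation gives $\Delta\lambda_{\beta\gamma}=\pa_\beta\pa_\gamma\sum_\alpha\lambda_{\alpha\alpha}+\pa(\Phi\sA\lambda)$. Thus, by \eqref{P1} and \eqref{BA2},
\begin{equation}\label{eta}
\lambda_j=\pa^2\chi_j+\eta_j,\qquad \eta_j=\pa^{-1}P_j(\Phi\sA\lambda),\qquad \|\eta_j\|_{L^2_{t,x}}\ls2^{-j}e^0_j .
\end{equation}
The Hessian part has the two structures used in \cite{SZZ}. For functions $a,b$, with subscripts denoting derivatives,
\begin{equation}\label{div}
da_\beta\wedge db_\gamma=d(a_\beta\,db_\gamma),\qquad da_\beta\wedge db_\gamma+db_\beta\wedge da_\gamma=\pa^2(\pa a\,\pa b).
\end{equation}
The second formula is schematic. It is the polarization of
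\[
2(a_{\alpha\beta}a_{\sigma\gamma}-a_{\sigma\beta}a_{\alpha\gamma})=\pa_\sigma\pa_\beta(a_\alpha a_\gamma)+\pa_\alpha\pa_\gamma(a_\sigma a_\beta)-\pa_\alpha\pa_\beta(a_\sigma a_\gamma)-\pa_\sigma\pa_\gamma(a_\alpha a_\beta).
\]

The next identity allows us to remove a band of frequencies from the frame without losing the exact Jacobian structure.

\begin{lemma}\label{split}
For complex functions $\zeta_\gamma$, set $\tilde F_\gamma=F_\gamma-\re(\zeta_\gamma\bar m)$ and $d^A=d+iA$. Then
\begin{gather}
d\tilde F_\gamma=\re\big((\lambda_\gamma-d^A\zeta_\gamma)\bar m\big)+\big(\Gamma^\sigma_{\alpha\gamma}+\re(\zeta_\gamma\bar\lambda^\sigma_\alpha)\big)F_\sigma\,dx^\alpha,\label{dFt}\\
dF_\beta\wedge dF_\gamma=d\tilde F_\beta\wedge d\tilde F_\gamma-dQ_{\beta\gamma},\qquad Q_{\beta\gamma}=\re\big(\bar\zeta_\gamma\lambda_\beta-\bar\zeta_\beta\lambda_\gamma+\bar\zeta_\beta d^A\zeta_\gamma\big).\label{Q}
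\end{gather}
\end{lemma}
\begin{proof}
Formula \eqref{dFt} follows from \eqref{struc}. Its inner product with $\tilde F_\beta$ gives $\tilde F_\beta\cdot d\tilde F_\gamma=F_\beta\cdot dF_\gamma+Q_{\beta\gamma}$. Apply $d$.
\end{proof}

\subsection{Schematic form of the equations}
We say that $Y$ is of \emph{curvature type} if it is a sum of terms
\[
\Phi N,\qquad \Phi\,\pa\sA,\qquad \Phi\,\Gamma\sA .
\]
Examples are $\pa(\Phi\sA)$ and, by \eqref{eqlam}, $\pa_tg^{-1}$. Define the real coefficients
\[
U^\alpha=2g^{\alpha\beta}A_\beta-V^\alpha,\qquad Z=-B+V^\alpha A_\alpha-g^{\alpha\beta}A_\alpha A_\beta ,
\]
and the symmetric operator $H=\pa_\alpha g^{\alpha\beta}\pa_\beta+i(U^\alpha\pa_\alpha+\frac12\pa_\alpha U^\alpha)+Z$. Equations \eqref{eqlam} and \eqref{lin} become
\begin{equation}\label{full}
(i\pa_t+H)u=\Phi\Gamma\pa u+Yu\quad\big({}+\Phi\lambda\bar\lambda w+\Phi\lambda\lambda\bar w\ \text{ if }u=w\big),
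\end{equation}
with $Y$ of curvature type. Let $H_k$ be obtained from $H$ by replacing $(g^{-1},U,Z)$ with
\[
(G,\sfU,\mathsf Z)=P_{\le k-10}(g^{-1},U,Z).
\]
The following proposition is proved in Section~7. The proof uses only the bootstrap assumptions and is independent of Section~6.

\begin{proposition}\label{source}
For every $k$, every fixed $C$ and every $Y$ of curvature type:

\emph{(a)} $\|\sA\|_{L^2_t\fM}\ls\eps^2$.

\emph{(b)} $\|2^k\Gamma\|_{\cY_k}+\|Y_{\le k+C}\|_{\cY_k}+\|2^{-k}\pa Z_{\le k+C}\|_{\cY_k}\ls\eps$. More precisely, $Y=Y^u+Y^b$ with $\|Y^b\|_{\cB_k}\ls\eps$ and $[P_nY^u]_k\ls\eps2^{(n-k)/4}$ for $n\le k+C$.

\emph{(c)} If $f=(i\pa_t+H_k)v_k$ and $|l-k|\le C_0$, then $\|f\,\overline{v_l'^z}\|_\cN\ls\eps\langle2^kz\rangle$.
\end{proposition}

\section{Balance laws and interaction Morawetz estimates}

\subsection{Balance laws}
Let $v$ be a wave $v_k$, or a combination $v_k+\theta v_l'^z$ with $|l-k|\le C_0$ and $|\theta|=1$. In the first case put $z=0$. Define
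\begin{gather*}
\sfD^\alpha=G^{\alpha\beta}\pa_\beta+\tfrac12(\pa_\beta G^{\alpha\beta}),\qquad M=|v|^2,\qquad p^\alpha=\im(\bar v\,\sfD^\alpha v),\\
T^{\alpha\gamma}=2\re(\sfD^\alpha v\,\overline{\sfD^\gamma v})-\tfrac12\pa_\beta\pa_\sigma(G^{\alpha\beta}G^{\gamma\sigma}M).
\end{gather*}

\begin{lemma}\label{balance}
We have
\[
\pa_tM+\pa_\alpha(2p^\alpha+\sfU^\alpha M)=\mathcal E,\qquad \pa_tp^\gamma+\pa_\alpha(T^{\alpha\gamma}+\sfU^\alpha p^\gamma)=\mathcal M^\gamma,
\]
where $\|\mathcal E\|_\cN+2^{-k}\|\mathcal M\|_\cN\ls\eps\langle2^kz\rangle^2$.
\end{lemma}
\begin{proof}
Let $f=(i\pa_t+H_k)v$. The function $v_l'^z$ satisfies its own equation with the translated operator $H_l^z$. By the fundamental theorem of calculus,
\[
(H_k-H_l^z)v_l'^z=\langle2^kz\rangle\,L\big(P_{\le k+C}(2^k\Phi\Gamma,\pa U,2^{-k}\pa Z),v_l'^z\big).
\]
So Proposition~\ref{source} and \eqref{key} give $\|f\,\overline{L(v)}\|_\cN\ls\eps\langle2^kz\rangle^2$. The mass law holds with $\mathcal E=2\im(\bar vf)$.

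For $q_\sigma=\im(\bar v\pa_\sigma v)$, a direct computation gives
\begin{multline*}
\pa_tq_\sigma+\pa_\alpha\Big(G^{\alpha\beta}\big[2\re(\pa_\beta\bar v\,\pa_\sigma v)-\tfrac12\pa_\beta\pa_\sigma M\big]+\sfU^\alpha q_\sigma\Big)\\
=\re\big(\bar v\,\pa_\alpha(\pa_\sigma G^{\alpha\beta}\pa_\beta v)\big)-\pa_\sigma\sfU^\alpha q_\alpha+M\pa_\sigma\mathsf Z+\re(\bar f\pa_\sigma v-\bar v\pa_\sigma f).
\end{multline*}
Multiply by $G^{\gamma\sigma}$, and move to the right side all terms by which the left side differs from the one claimed. Each such term contains a derivative of $G$. All functions involved have frequency $\ls2^k$, and $G$, $2^{-k}\pa G$, $2^{-k}\sfU$ are bounded in $L^\infty_t\fM$. Hence $2^{-k}\mathcal M$ is a sum of terms $\phi\,L(f,\bar v)$ and $\phi\,L(R,v,\bar v)$ and their conjugates, where $\phi$ is bounded in $L^\infty_t\fM$ and
\[
R\in\{2^k\pa G,\ \pa_tG,\ \pa\sfU,\ 2^{-k}\pa\mathsf Z\}.
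\]
Now apply Proposition~\ref{source}(b) and \eqref{key}.
\end{proof}

Since $1\in\fM$, the mass law gives
\begin{equation}\label{energy}
\|v_k\|_{L^\infty_tL^2_x}\le2 .
\end{equation}

\subsection{The interaction identity}
Take two functions $v,v'$ as above, with frequencies $2^k$ and $2^j$, $j\le k$. Unprimed quantities are evaluated at $x$ and primed ones at $y$. Let $a$ be one of the convex weights
\[
a(x)=|x|,\qquad a(x)=(r^2+|x-z|^2)^{1/2}.
\]
Subscripts on $a$ denote derivatives, evaluated at $x-y$. The functions $a_\gamma$ are bounded in $\fM$. Put
\[
\mathcal I=\iint a_\gamma(p^\gamma M'-Mp'^\gamma)\,dx\,dy,\qquad \Theta^\alpha=(\sfD^\alpha v)v'-v(\sfD'^\alpha v').
\]
By \eqref{energy}, $|\mathcal I|\le C2^k$. We claim that
\begin{equation}\label{mor}
\frac{d\mathcal I}{dt}=2\iint a_{\alpha\gamma}\re(\Theta^\alpha\bar\Theta^\gamma)-\frac12\iint a_{\alpha\beta\gamma\sigma}(G+G')^{\alpha\beta}(G+G')^{\gamma\sigma}MM'+\mathcal J_1+\mathcal J_2,
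\end{equation}
where
\begin{align*}
\mathcal J_1&=\iint a_{\alpha\gamma}(\sfU^\alpha-\sfU'^\alpha)(p^\gamma M'-Mp'^\gamma),\\
\mathcal J_2&=\iint a_\gamma(\mathcal M^\gamma M'+p^\gamma\mathcal E'-\mathcal Ep'^\gamma-M\mathcal M'^\gamma).
\end{align*}
Indeed, Lemma~\ref{balance} gives
\[
\frac{d\mathcal I}{dt}=\iint a_{\alpha\gamma}(T^{\alpha\gamma}M'+MT'^{\alpha\gamma}-4p^\alpha p'^\gamma)+\mathcal J_1+\mathcal J_2 .
\]
Expand $\Theta^\alpha\bar\Theta^\gamma$ using $\bar v\,\sfD^\alpha v=\frac12\pa_\beta(G^{\alpha\beta}M)+ip^\alpha$, and move the remaining derivatives onto $a$. This gives \eqref{mor}. By the definition of $\cN$ and Lemma~\ref{balance},
\begin{equation}\label{J2}
\int|\mathcal J_2|\,dt\ls\eps2^k\langle2^kz_0\rangle^2,
\end{equation}
where $z_0$ is the translation, if any, that occurs in $v$ and $v'$.

\subsection{Comparable frequencies}
\begin{proposition}\label{bal}
The bound \eqref{BA4} holds with a constant independent of $C_*$.
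\end{proposition}
\begin{proof}
Take $v=v'=v_k+\theta v_l'^z$ and $a=|x|$, and write $\omega=\langle2^kz\rangle$. By \eqref{BA4},
\[
\|M\|_{L^2_t\dot H^\kappa}+2^{-k}\|p\|_{L^2_t\dot H^\kappa}\ls2^{k/2}\omega .
\]
The first term in \eqref{mor} is nonnegative. The Fourier transform of $a_{\alpha\beta\gamma\sigma}$ is $-c_d\xi_\alpha\xi_\beta\xi_\gamma\xi_\sigma|\xi|^{-d-1}$ with $c_d>0$. Since $G-I$ is $O(\eps)$ in $\fM$, the second term in \eqref{mor} is at least $C^{-1}\|M\|_{\dot H^\kappa}^2$.

For $\mathcal J_1$, apply Proposition~\ref{source}(b) to $Y=\pa U$. We obtain $\sfU=\sfU^b+\sum_{n\le k}\sfU^u_n$, where
\[
\|\sfU^b\|_{L^2_t\dot H^{1-\kappa}}\ls\eps2^{-k/2},\qquad \sfU^u_n=\pa^{-1}P_nP_{\le k-10}Y^u .
\]
Note that $1-\kappa=\frac{d-1}2\in(-s_0,\frac d2)$ and $a_{\alpha\gamma}\in\fB$. So \eqref{P2} gives
\[
\|\sfU^b\,(a_{\alpha\gamma}*M)\|_{\dot H^{-\kappa}}\ls\|\sfU^b\|_{\dot H^{1-\kappa}}\|M\|_{L^1},
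\]
and likewise with $p$ in place of $M$. Thus $\sfU^b$ contributes $\ls\eps2^k\omega$ to $\int|\mathcal J_1|dt$.

Put $\Psi_n=K_n*|P_nY^u|$. Considering separately $|x-y|\le2^{-n}$ and $|x-y|>2^{-n}$, we find
\[
|\sfU^u_n(x)-\sfU^u_n(y)|\ls|x-y|\,(\Psi_n(x)+\Psi_n(y)).
\]
Also $|a_{\alpha\gamma}|\ls|x-y|^{-1}$ and $|p|\ls2^kK_k*M$. So the terms $\sfU^u_n$ contribute $\ls2^k\sum_{n\le k}[\Psi_n]_k\ls\eps2^k$.

Integrating \eqref{mor} and using \eqref{J2}, we get $\|M\|_{L^2_t\dot H^\kappa}^2\le C2^k\omega^2$ for small $\eps$. Polarization over $\theta\in\{\pm1,\pm i\}$ finishes the proof.
\end{proof}

\subsection{Separated frequencies}
\begin{proposition}\label{unbal}
The bound \eqref{BA3} holds with a constant independent of $C_*$.
\end{proposition}
\begin{proof}
Take $v=v_k$ and $v'=v'_j$ with $k-j>C_0$. Let
\[
\Lambda=\sup_{r\ge2^{-j},\,z}\ r^{-1}\iiint_{|x-y-z|\le r}MM'<\infty .
\]
Use $a=(r^2+|x-z|^2)^{1/2}$ with $r\ge2^{-j}$. In this paragraph $C$ depends only on $d$. On $|x-y-z|\le r$ we have $(a_{\alpha\gamma})\ge(Cr)^{-1}I$. Moreover
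\[
|\pa v|^2|v'|^2\le C\big(|\Theta|^2+|v|^2|\pa v'|^2+|(\pa G,\pa G')|^2MM'\big),\qquad |(\pa G,\pa G')|\ls\eps2^k,
\]
while $|v|^2\le C4^{-k}K_k*|\pa v|^2$ and $|\pa v'|^2\le C4^jK_j*|v'|^2$. Since $|\pa^4a|\le C(r+|x-y-z|)^{-3}$, the time integral of the second term in \eqref{mor} is at most $Cr^{-2}\Lambda\le C4^j\Lambda$. Suppose we know that
\begin{equation}\label{J1}
\int|\mathcal J_1|\,dt\ls\eps2^k .
\end{equation}
Then integrating \eqref{mor} and taking the supremum over $r,z$ gives $4^k\Lambda\le C2^k+(C4^j+\frac144^k)\Lambda$. For large $C_0$ we conclude that $\Lambda\le C2^{-k}$. This is \eqref{BA3} for $r\ge2^{-j}$. The case $r<2^{-j}$ follows from $|v'|^2\le CK_j*|v'|^2$.

It remains to prove \eqref{J1}. Let $b\in\{M,2^{-k}p\}$ and $b'\in\{M',2^{-j}p'\}$. It suffices to bound $\int|\iint a_{\alpha\gamma}\sfU\,bb'|\,dt$ by $\eps$, and likewise with $\sfU'$. Decompose $a_{\alpha\gamma}=\sum_{l\le j+1}a^l$, where $a^l$ is supported in the ball of center $z$ and radius $2^{-l}$, and $|\pa^na^l|\ls2^{l(1+n)}$. We estimate the contribution of the pair $(a^l,P_n\sfU)$ in two ways.

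First, $\|P_n\sfU\|_\infty\ls\eps2^n$ by Lemma~\ref{fixed}. So \eqref{BA3} gives the bound $\eps2^{n-k}$. Second, $\|P_n\sfU\|_{\cY_k}\ls\eps2^{-n}$ by Proposition~\ref{source}(b), and $\|a^l*b'\|_\fM\ls2^l$. So \eqref{key} gives the bound $\eps2^{l-n}$. Now
\[
\sum_{n\le k}\sum_{l\le k+1}\min\{2^{n-k},2^{l-n}\}\ls\sum_{n\le k}(1+k-n)2^{n-k}\ls1 .
\]
For $\sfU'$ the two bounds are $\eps2^{n-k}\le\eps2^{n-j}$ and $\eps2^{l-n}$, and the same sum applies with $j$ in place of $k$.
\end{proof}

\section{Nonlinear estimates}

We now prove Proposition~\ref{source}.

\subsection{$L^2$ bounds}
\begin{lemma}\label{L2}
Let $e=e^0$ or $e^1$. If $Y$ is of curvature type, or $Y=\Phi\sA\sA$, then
\begin{equation}\label{L2Y}
\|Y_n\|_{L^2_{t,x}}\ls c_ne_n .
\end{equation}
The same bound holds for $\Phi\lambda\bar\lambda$ and $Z$, unless $d=2$ and $e=e^0$. For $d\ge3$ it also holds for $\Phi\lambda\lambda$.
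\end{lemma}
\begin{proof}
For $l-j>C_0$, \eqref{bil} gives
\begin{equation}\label{lh}
\|\lambda_j^z\lambda_l\|_{L^2_{t,x}}\ls2^{(j-l)/2}c_je_l ,
\end{equation}
and the same with a conjugate on either factor. For $|l-j|\le C_0$, \eqref{BA4} gives
\begin{equation}\label{hh}
\|L(\lambda_j,\bar\lambda_l)\|_{L^2_t\dot H^\kappa}\ls2^{\kappa j}c_je_j,\qquad \|\lambda_j\wedge\bar\lambda_l\|_{L^2_t\dot H^{\kappa-1}}\ls2^{(\kappa-1)j}c_je_j .
\end{equation}
For the second bound, insert \eqref{eta}. By \eqref{div}, the main term is $2^{-j}\pa L(\lambda_j,\bar\lambda_l)$. The terms containing $\eta$ have frequency $\ls2^j$ and size $2^{-j}e^0_je_j$ in $L^2_tL^1_x$. Since $\kappa-1+\frac d2=\frac12>0$, Bernstein's inequality bounds them as claimed.

Summing \eqref{lh} and \eqref{hh}, we obtain \eqref{L2Y} for $N$. For $\lambda\bar\lambda$ the high-high sum is $\sum_{j\ge n-C}2^{\kappa(j-n)}c_je_j$. With $e=e^i$ this is $\ls c_ne_n$ when $s_i>\kappa+2\delta$, which fails only for $d=2$, $i=0$. For $\lambda\lambda$ and $d\ge3$, use \eqref{L4}. Since $s_i+2\delta<\frac d2$, \eqref{P1} shows that multiplication by $\Phi$ preserves these bounds.

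By \eqref{eqG} and \eqref{eqAV}, $\pa\sA=\sR(\Phi N+\Phi\Gamma\Gamma+h\pa\sA)$. The number $q=\sup_n\|P_n\pa\sA\|_{L^2_{t,x}}/(c_ne_n)$ is finite, because the solution is smooth and $\sA\in L^\infty_t\fB$. By \eqref{P1}, \eqref{P3} and Lemma~\ref{fixed}, $q\ls1+\eps^2q$. This proves \eqref{L2Y} for $\pa\sA$, and \eqref{P3} then gives it for $\sA\sA$. Finally,
\begin{equation}\label{Zf}
Z=\sR(\Phi\lambda\bar\lambda)+\pa^{-1}(\Phi\sA\lambda\bar\lambda)+\Phi\sA\sA
\end{equation}
by \eqref{eqB}, and the middle term is estimated by \eqref{P2}.
\end{proof}

In particular $\|\sA\|_{L^2_t\dot B^{d/2}_{2,1}}\ls\sum_nc_n^2\ls\eps^2$. This is Proposition~\ref{source}(a).

\subsection{The metric}
\begin{lemma}\label{metric}
For every $k$ we can write $\Gamma=\Gamma^u+\Gamma^b$ with
\[
\big[\|\Gamma^u\|_{\cW^{1/2}_y}\big]_k+\|\Gamma^b\|_{\cB_k}\ls\eps2^{-k}.
\]
In particular, by Lemma~\ref{weight}(a), $\|2^k\Gamma\|_{\cY_k}\ls\eps$.
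\end{lemma}
\begin{proof}
Let $\chi^\flat$, $\lambda^\flat$, $\eta^\flat$ be the sums of $\chi_j$, $\lambda_j$, $\eta_j$ over $|j-k|\le10C_0$. Let $\chi^\sharp$, $\lambda^\sharp$, $\eta^\sharp$ be the sums over $|j-k|\le20C_0$. Apply Lemma~\ref{split} with $\zeta_\gamma=\pa_\gamma\chi^\flat$. By \eqref{BA1},
\begin{equation}\label{zeta}
\|\zeta\|_{L^\infty_t\fM}\ls\eps,\qquad \|\zeta\|_{L^\infty_t\dot H^s}\ls\eps2^{(s-d/2)k}.
\end{equation}
In view of \eqref{eqG} and \eqref{Q}, we set
\[
\Gamma^u=\sS\pa^{-1}(d\tilde F_\beta\wedge d\tilde F_\gamma),\qquad \Gamma^b=-\sS\pa^{-1}dQ_{\beta\gamma}.
\]

\emph{Step 1.} We claim that
\begin{equation}\label{E}
\|(\zeta\bar\lambda,\ \zeta\,d\bar\zeta,\ A\zeta,\ \eta^\flat,\ \Gamma^b)\|_{L^2_t\dot H^{(d-1)/2}}\ls\eps2^{-k/2}.
\end{equation}
For $\zeta\bar\lambda^\sharp$ and $\zeta\,d\bar\zeta$, use \eqref{BA4} and $\kappa\le\frac{d-1}2$. For $l<k-20C_0$, \eqref{lh} bounds $\zeta\bar\lambda_l$ in this norm by $\eps2^{-k/2}2^{(l-k)/2}c_l$. For $l>k+20C_0$ the bound is $\eps2^{-k/2}c_l$, and these terms are almost orthogonal. The bounds for $A\zeta$ and $\eta^\flat$ follow from \eqref{BA2}, \eqref{zeta} and \eqref{eta}. Hence $Q$, and therefore $\Gamma^b$, obeys the same bound.

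\emph{Step 2.} We show that $\|\pa^{-1}dQ\|_{L^2_t\dot H^{-\kappa}}\ls\eps2^{-3k/2}$, which is the desired bound for $\Gamma^b$. Here $-\kappa=\frac{d-1}2-1$. In $Q$, write
\[
\lambda=(\lambda-\lambda^\sharp)+\eta^\sharp+\pa^2\chi^\sharp .
\]
The terms with $\lambda-\lambda^\sharp$ have frequency $\gtrsim2^k$, so Step 1 suffices for them. The terms $\bar\zeta\eta^\sharp$ and $A\zeta\bar\zeta$ are bounded by \eqref{P1} and \eqref{zeta}, since $\eta^\sharp$ and $A$ are bounded in $L^2_t\fM$. The remaining part $Q^0$ satisfies
\[
dQ^0_{\beta\gamma}=-\re\big(d\chi^\sharp_\beta\wedge d\bar\chi^\flat_\gamma+d\bar\chi^\flat_\beta\wedge d\chi^\sharp_\gamma\big)+\tfrac12\big(d\bar\chi^\flat_\beta\wedge d\chi^\flat_\gamma+d\chi^\flat_\beta\wedge d\bar\chi^\flat_\gamma\big).
\]
By \eqref{div}, this consists of two derivatives of the Hermitian products $\pa\chi^\sharp\pa\bar\chi^\flat$, $\pa\chi^\flat\pa\bar\chi^\flat$ and their conjugates. By \eqref{BA4}, these products have size $\eps2^{-3k/2}$ in $L^2_t\dot H^{(d-1)/2}$. This completes Step 2.

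\emph{Step 3.} Fix $t$ and $y$. Let $E(t)$ be the $\dot H^{(d-1)/2}$ norm of the functions in \eqref{E}. We have $\lambda-d\zeta=(\lambda-\lambda^\flat)+\eta^\flat$. So \eqref{dFt}, Lemma~\ref{fixed} and Lemma~\ref{weight}(a),(b) give
\[
\|d\tilde F\|_{\dot H^{s_0}}\ls\eps,\qquad \|d\tilde F\|_{\cX_y}\ls\|\lambda-\lambda^\flat\|_{\cX_y}+E(t)+\|\Gamma^u\|_{\cX_y}.
\]
By Lemma~\ref{weight}(c), $\|\Gamma^u\|_{\cX_y}\ls\eps\|d\tilde F\|_{\cX_y}$. This is finite because $d\tilde F\in H^\infty$, so the last term can be absorbed. The other estimate in Lemma~\ref{weight}(c) now gives
\[
\|\Gamma^u\|_{\cW^{1/2}_y}\ls\|\lambda-\lambda^\flat\|_{\cX_y}^2+E(t)^2 .
\]
Apply $[\,\cdot\,]_k$. By \eqref{wbil}, the first term contributes $\ls2^{-k}\sum_jc_j^2$. By \eqref{E} and \eqref{BA1}, the second contributes $\ls\eps^22^{-k}$.
\end{proof}

\subsection{Coefficients of curvature type}
We prove the decomposition in Proposition~\ref{source}(b). Once it is known, the bound for $Y_{\le k+C}$ in $\cY_k$ follows by summing over $n$.

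Let $\lambda^{lo}=\lambda_{\le k-10C_0}$ and $N^u=\lambda^{lo}\wedge\bar\lambda^{lo}$. Every dyadic term of $N-N^u$ has a factor of frequency $\gtrsim2^k$. Since $\kappa-1\le-\kappa$, \eqref{lh} and \eqref{hh} give $\|N-N^u\|_{\cB_k}\ls\eps^2$. On the other hand, by Cauchy--Schwarz and \eqref{wbil},
\[
\big[\|N^u\|_{\cW_y^{1/4}}\big]_k\ls\sum_{j\le l\le k}2^{l/4}\,2^{(j+l)/4-k}c_jc_l\ls\eps^22^{-k/4}.
\]
Both estimates are preserved by $\Phi$, $\sR$ and $\sS$. Also $|P_nf(y)|\ls2^{n/4}\|f\|_{\cW^{1/4}_y}$. By \eqref{eqAV}, this gives the decomposition for $\Phi N$, $\Phi\pa A$ and $\Phi\pa V$.

Next write
\[
\Phi\Gamma\sA=\Phi\Gamma\sA_{>k}+\Phi\Gamma^b\sA_{\le k}+\Phi\Gamma^u\sA_{\le k}.
\]
The first term is $O(\eps)$ in $\cB_k$ by \eqref{P2}, since \eqref{L2Y} gives $\|\sA_{>k}\|_{L^2_t\dot H^{1-\kappa}}\ls\eps2^{-k/2}$. The second is $O(\eps)$ in $\cB_k$ since $\|\sA_{\le k}\|_\fM\ls2^k$. For the third, Lemma~\ref{weight}(a),(b) gives
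\[
|P_n(\Phi\Gamma^u\sA_{\le k})(y)|\ls2^{(n+k)/2}\|\Gamma^u\|_{\cW^{1/2}_y}.
\]
So its $n$th piece has $[\,\cdot\,]_k$ norm $\ls\eps2^{(n-k)/2}$.

Finally, $\Phi\pa\Gamma=\pa(\Phi\Gamma)+\Phi\Gamma\Gamma$. The part $P_{>k}\pa(\Phi\Gamma)$ is $O(\eps)$ in $\cB_k$ by \eqref{L2Y} and \eqref{easy}. So is $P_{\le k}\pa(\Phi\Gamma^b)$, by Lemma~\ref{metric}. The same lemma gives $[P_n\pa(\Phi\Gamma^u)]_k\ls\eps2^{n-k}$.

\subsection{The potential}\label{pot}
If $d\ge3$, the bound for $Z$ in Proposition~\ref{source}(b) follows from Lemma~\ref{L2} and \eqref{easy}.

Let $d=2$, so that $s_0=0$ and $\kappa=\frac12$. Put $\lambda^{hi}=\lambda_{>k+10C_0}$. In \eqref{Zf}, write $Z=Z'+Z''$, where $Z''=\sR(\Phi\lambda^{hi}\bar\lambda^{hi})$. Then $|Z''_n|\ls K_n*|\lambda^{hi}|^2$. By \eqref{BA3} and Minkowski's inequality,
\begin{equation}\label{Z2}
\sup_z\iint|Z_n''^{\,z}||v_j|^2\ls\eps^22^{\min\{n,j\}-k}\qquad\text{for }j\le k+5C_0 .
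\end{equation}

We claim that $Z'$ is the sum of a function of size $\eps2^{k/2}$ in $L^2_t\dot H^{1/2}$ and a function of size $\eps2^{-k/2}$ in $L^2_t\dot H^{-1/2}$. This property is preserved by $\Phi$ and $\sR$. It holds for any function whose dyadic pieces are uniformly $O(\eps)$ in $L^2_{t,x}$. That covers the following terms:
\begin{itemize}
\item $\Phi\sA\sA$, by \eqref{L2Y};
\item $\pa^{-1}(\Phi\sA\lambda\bar\lambda)$, since $\|\sA\lambda\bar\lambda\|_{L^2_tL^1_x}\ls\eps^2$ by \eqref{BA2};
\item the terms of $\lambda\bar\lambda-\lambda^{hi}\bar\lambda^{hi}$ with separated frequencies, by \eqref{lh}.
\end{itemize}
The remaining terms of $\lambda\bar\lambda-\lambda^{hi}\bar\lambda^{hi}$ have comparable frequencies $2^j\ls2^k$. By \eqref{hh} they sum in $L^2_t\dot H^{1/2}$ as claimed. Consequently
\begin{equation}\label{Z1}
\|2^{-k}\pa Z'_{\le k+C}\|_{\cB_k}\ls\eps,\qquad \|Z'_l\|_{L^2_{t,x}}\ls\eps\quad\text{for }|l-k|\le C .
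\end{equation}
Together with \eqref{Z2}, this completes the proof of Proposition~\ref{source}(b).

\subsection{The source terms}
Let $u=u^i$ and $e=e^i$. By \eqref{full}, apart from the two extra terms for $w$,
\[
(i\pa_t+H_k)u_k=\sum_j\big\{(H_kP_k-P_kH)u_j+P_k(\Phi\Gamma\pa u_j+Yu_j)\big\}.
\]
We divide by $e_k$, multiply by $\overline{v_l'^z}$ with $|l-k|\le C_0$, and estimate in $\cN$.

\emph{The terms with $|j-k|\le3C_0$.} Only coefficient frequencies $\ls2^k$ contribute. We write $H_kP_k-P_kH=[H_k,P_k]+P_k(H_k-H)$. The coefficients of $H_k-H$ have frequency $\gtrsim2^k$, so in both parts we may put a derivative on the coefficient at the cost of a factor $2^{-k}$. Thus these terms have the form
\[
L\big(P_{\le k+C}(2^k\Phi\Gamma,\ Y,\ 2^{-k}\pa Z),\,u_j\big),
\]
with $Y$ of curvature type. They are bounded by Proposition~\ref{source}(b) and \eqref{key}.

\emph{The terms with $|j-k|>3C_0$.} Now $P_ku_j=0$, and the coefficient has frequency $2^n$ with $|n-\max\{j,k\}|\le5$. These terms have the form $L(R_n,u_j)$, with $R$ of curvature type or $R=Z$. We claim that for any wave $v_j$,
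\begin{equation}\label{far}
\|L(R_n,v_j)\,\overline{v_l'^z}\|_{L^1_{t,x}}\ls\eps2^{-\frac{d-1}2|j-k|}.
\end{equation}
This follows from \eqref{bil} whenever $\|R_n\|_{L^2_{t,x}}\ls\eps2^{-s_0n}$. By Lemma~\ref{L2}, the only other case is $R=Z$ with $d=2$. There we use the decomposition of Section~\ref{pot} with $\max\{j,k\}$ in place of $k$. The part $Z'$ is covered by \eqref{Z1}, and the part $Z''$ by \eqref{Z2} and Cauchy--Schwarz.

We have to sum \eqref{far} against $e_j/e_k$. This ratio is at most $2^{\delta(j-k)}$ for $j>k$, and at most $2^{(s_i+\delta)(k-j)}$ for $j<k$. Since $s_0+\delta$ and $s_2+\delta$ are less than $\frac{d-1}2$, only the case $i=1$, $j<k$ remains. In that case we use $\|R_n\|_{L^2_{t,x}}\ls e^1_k$ from Lemma~\ref{L2}, and regard $\lambda_j$ as $e^0_j$ times a wave. Then \eqref{bil} bounds the normalized term by $2^{(j-k)/2}c_j$, which sums to $O(\eps)$.

\emph{The extra terms for $w$.} Here $d\ge3$. Let $R=\Phi\lambda\bar\lambda$ or $\Phi\lambda\lambda$. The terms with $|j-k|>3C_0$ satisfy \eqref{far} by Lemma~\ref{L2}. For the others, let $R^u$ be the same expression formed from $\lambda^{lo}$. Then \eqref{bil}, \eqref{lh} and \eqref{L4} give
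\[
[R^u]_k\ls\eps^2,\qquad \|R-R^u\|_{L^2_{t,x}}\ls\eps^22^{-s_0k}.
\]
Using \eqref{L4} once more for the two waves, we bound these terms by $\eps^2$ in $L^1_{t,x}$. This proves Proposition~\ref{source}(c). \qed

\section{Proof of the main theorem}

\subsection{Smooth local solutions}
\begin{proof}[Proof of Proposition~\ref{local}]
We use the parabolic regularization of \cite{SS,So}. Let $\Pi$ be the normal projection and $0<\nu\le1$. The system $\pa_tF=g^{\alpha\beta}(\nu+J\Pi)\pa_\alpha\pa_\beta F$ is strongly parabolic, since $J\Pi$ is antisymmetric. It is therefore locally solvable in $\iota+H^\infty$ \cite[Chapter 15]{Tay}. Composing with the flow of the tangential velocity, we solve $\pa_tF=(\nu+J)\mathbf H$. By \eqref{var},
\[
\big(D_t-(\nu+i)D^\gamma D_\gamma\big)D^n\lambda=\sum_{n_1+n_2+n_3=n}D^{n_1}\lambda*D^{n_2}\lambda*D^{n_3}\lambda ,
\]
where $*$ denotes contractions, with conjugates allowed. Hamilton's inequality \cite[Section 12]{Ham} states that $\|D^j\lambda\|_{2n/j}\le C_n\|\lambda\|_\infty^{1-j/n}\|D^n\lambda\|_2^{j/n}$, with a constant independent of the metric. It gives
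\[
\tfrac d{dt}\|D^n\lambda\|_2^2\le C_n\|\lambda\|_\infty^2\|D^n\lambda\|_2^2 .
\]
Also $|\pa_tg|\ls|\lambda|^2$. So while $\int\|\lambda\|_\infty^2dt$ is bounded, the metrics are uniformly equivalent, and the Sobolev and Kato inequalities bound each $\|D^n\lambda\|_\infty$. Integrating $\pa_t\Gamma^\gamma_{\alpha\beta}=\lambda*D\lambda$ and the equation for $F$ then bounds $F-\iota$ in each $H^n$, by induction on $n$. This gives a lifespan and bounds independent of $\nu$, and we let $\nu\to0$. The same estimates with $\nu=0$ give the continuation criterion.

Write the difference of two nearby solutions as $F'-F=\re(w\bar m)+W^\gamma F_\gamma$. Up to errors quadratic in $F'-F$, the function $w$ solves \eqref{lin}, and $\pa_tW$ is linear in $(W,w,\pa w)$ with smooth bounded coefficients. Hence $\mathcal E_n=\|w\|_{H^{n+1}}+\|W\|_{H^n}$, defined with covariant derivatives, satisfies
\[
\tfrac d{dt}\mathcal E_n\ls\mathcal E_n+\|F'-F\|_{H^{n'}}^2
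\]
for some $n'=n'(n)$. Interpolating with the higher norms bounds the last term by $\mathcal E_0$. This gives uniqueness and Lipschitz dependence. If the data differ by $O(\tau)$ in $H^\infty$, the errors are then $O(\tau^2)$. So the difference quotients converge to the solution of the linear system, which depends continuously on the parameter.
\end{proof}

\subsection{The initial gauge}\label{init}
Let $F_0\in\cD(\eps)$ and $F_0^n=P_{\le n}F_0$. The metric of $F_0^n$ differs from $P_{\le n}g_0$ by $O(\|\pa F_0\|_{BMO}^2)=O(\eps^2)$, and $\|\pa(F_0^{n+1}-F_0^n)\|_\infty\ls\eps$. So the segments joining $F_0^n$ to $F_0^{n+1}$ lie in $\cD(C\eps)$. If $F_0\in\iota+H^\infty$, then $F_0^n-\iota$ tends in $H^\infty$ to $F_0-\iota$ as $n\to\infty$, and to $0$ as $n\to-\infty$. Thus a finite polygon in $\cD(C\eps)\cap(\iota+H^\infty)$ joins $\iota$ to $F_0$. Transporting a constant normal frame along it gives frames with $\pa m\in H^\infty$.

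Suppose that, at a point $\hat F$ of the polygon, the gauge exists and satisfies \eqref{BA0}. The metric is close to $I$ in both coordinate systems, so $y$ is uniformly bi-Lipschitz. In the original coordinates $\Delta y=h\pa^2y+\Phi\Gamma\pa y$. By \eqref{P1},
\[
\|\pa^2y\|_{\dot H^{s_0}}\ls\eps\big(1+\|\pa^2y\|_{\dot H^{s_0}}\big),
\]
so $\pa y$ and $(\pa y)^{-1}$ are bounded in $\fM$. It follows that $f\mapsto f\circ y^{-1}$ is bounded on $\dot H^s$ for $0\le s<\frac d2$. For $s\le1$ this is interpolation, and for larger $s$ we use induction, the chain rule and \eqref{P1}. In the new coordinates $\lambda=\big((\pa y)^{-1}(\pa y)^{-1}\pa^2\hat F\big)\circ y^{-1}\cdot m$. Since $m\in\fM$ by Lemma~\ref{fixed},
\begin{equation}\label{data}
\|\lambda\|_{\dot H^{s_i}}\ls\|\pa^2\hat F\|_{\dot H^{s_i}},\qquad i=0,1 .
\end{equation}
Lemma~\ref{fixed} now improves \eqref{BA0} to $O(\eps)$. By continuity along the polygon, the gauge exists at $F_0$ and satisfies \eqref{data}.

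\subsection{Closing the bootstrap: proof of (i)}
Let $F$ be the maximal smooth solution, and transport the normal frame in time. The gauge exists and the bootstrap assumptions hold for a short time. On any interval where they hold:
\begin{itemize}
\item \eqref{BA1} is improved by \eqref{energy}, and then \eqref{BA0} by Lemma~\ref{fixed};
\item \eqref{BA2} is improved by Proposition~\ref{source}(a);
\item \eqref{BA3} and \eqref{BA4} are improved by Propositions~\ref{unbal} and~\ref{bal}.
\end{itemize}
By \eqref{BA0}, $\det\pa y$ stays away from zero on compact subintervals of the lifespan. So the gauge and the bounds persist on the whole lifespan. Now \eqref{energy}, \eqref{data} and Lemma~\ref{fixed} give \eqref{m1} and the first bound in \eqref{m2}. By Bernstein's inequality and \eqref{BA4},
\[
\|\lambda_k\|_{L^4_tL^\infty_x}\ls2^{\frac{d-1}2k}\min\{e^0_k,e^1_k\}.
\]
Since $\frac{d-1}2=\frac13s_0+\frac23s_1$, summing over $k$ gives the second bound in \eqref{m2}. By Proposition~\ref{local} the solution is global forward in time. Reversing the orientation reverses time, so (i) is proved.

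For $d\ge3$ we have also shown that smooth solutions of \eqref{lin} satisfy
\begin{equation}\label{wL2}
\|w\|_{L^\infty_tL^2_x}\ls\|w(0)\|_{L^2}.
\end{equation}

\subsection{Rough data: proof of (ii)}
We first approximate $F_0\in\cD(\eps)$ by data that are flat outside a compact set. Fix $n\ge1$. For $j\ge-n$ put $r_j=2^n(1+2^{-(j+n)/2})$. Since $r_j-r_{j+1}\gtrsim2^{-j}$, there are cutoffs $\varphi_j$ which equal $1$ for $|x|\le r_{j+1}$, vanish for $|x|\ge r_j$, and satisfy $|\pa^q\varphi_j|\ls_q2^{jq}$. Choose an affine isometry $\iota_n$ with $\iota_n(0)=F_0^{-n}(0)$ and $|\pa\iota_n-\pa F_0^{-n}(0)|\ls\eps$. Set
\[
\hat F^n_0=\iota_n+\varphi_{-n}(F_0^{-n}-\iota_n)+\sum_{-n<j\le n}\varphi_jP_jF_0\ \in\ \iota_n+C_c^\infty .
\]
At each point, $\pa\hat F_0^n$ is within $O(\eps)$ of $\pa\iota_n$ or of some $\pa F_0^j$. So its metric is $I+O(\eps)$.

The term with $\varphi_{-n}$ is a bump at scale $2^n$ with slope $O(\eps)$. Also $\|\varphi_jP_jF_0\|_{\dot H^s}\ls2^{js}\|P_jF_0\|_2$ for $s\ge0$. Hence $\hat F^n_0\in\cD(C\eps)$. Since $\hat F_0^n=F_0^n$ for $|x|\le2^n$, we have $\hat F_0^n\to F_0$ locally uniformly.

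Let $F^n$ be the corresponding solutions in our gauge, translated so that the initial coordinate change $y_n$ fixes the origin. They satisfy \eqref{m1}, and by Lemma~\ref{fixed} the derivatives $\pa_tF^n$ are bounded in $L^\infty_tL^{d,\infty}_x$. Along a subsequence, $F^n$ and the bi-Lipschitz maps $y_n$ converge locally uniformly. By interpolation, $\pa F^n$ converges in $L^q_{loc}$ for every $q<\infty$. Equation \eqref{SMCF} is linear in $(\pa_tF,\pa^2F)$ with coefficients depending continuously on $\pa F$, so it passes to the limit. This proves (ii).

\subsection{Well-posedness: proof of (iii)}
Let $d\ge3$ and $s=\frac d2+1$. Consider a segment of smooth data $F_0^\tau$ in $\cD(C\eps)$. By \eqref{m2} and Proposition~\ref{local}, the solutions $F^\tau=S(F_0^\tau)$ are $C^1$ in $\tau$. Write $\pa_\tau F^\tau=\re(w\bar m)+W^\gamma F_\gamma$. The computation that gave \eqref{eqAV} now gives $\pa W=\sS\sR(\Phi\re(w\bar\lambda))$. Therefore
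\[
\|W\|_2\ls\|\pa W\|_{\frac{2d}{d+2}}\ls\|\lambda\|_d\|w\|_2\ls\|w\|_2 .
\]
Since $\|w(0)\|_2\ls\|\pa_\tau F_0^\tau\|_2$, \eqref{wL2} yields $\|\pa_\tau F^\tau\|_{L^\infty_tL^2_x}\ls\|\pa_\tau F_0^\tau\|_2$.

Given distinct smooth data $F_0,F_0'$, choose $n$ with $2^{sn}\|F_0-F_0'\|_2\sim\eps$. Then $\|\pa P_{\le n}(F_0-F_0')\|_\infty\ls\eps$. Join $F_0$ to $P_{\le n}F_0$ and $P_{\le n}F_0'$ to $F_0'$ as in Section~\ref{init}, and join the two truncations by a segment. This polygon lies in $\cD(C\eps)$, and its $L^2$ length is
\[
\ls\eps2^{-sn}+\|F_0-F_0'\|_2\ls\|F_0-F_0'\|_2 .
\]
This proves \eqref{lip} for smooth data. Taking $F_0'=\iota$ shows that $S(F_0)-\iota\in L^\infty_tL^2_x$. The bound for $W$ applies also to $V$, so $\pa_tF$ is locally bounded in $L^2$. Hence $S(F_0)-\iota\in C_b(\R;H^s)$ for smooth data.

We finish with the argument of Bona and Smith \cite{BS}. For $F_0\in\cD(\eps)\cap(\iota+H^s)$, put
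\[
\gamma_n=\sum_j2^{-|j-n|/10}2^{sj}\|P_j(F_0-\iota)\|_2 .
\]
By \eqref{lip} and \eqref{m2},
\[
\|S(F_0^{n+1})-S(F_0^n)\|_{L^\infty_tL^2_x}\ls2^{-sn}\gamma_n,\qquad \|S(F_0^n)-\iota\|_{L^\infty_t\dot H^{s+3/4}}\ls2^{3n/4}\gamma_n .
\]
Hence $2^{sk}\|P_k(S(F_0^{n+1})-S(F_0^n))\|_{L^\infty_tL^2_x}\ls2^{-\frac34|k-n|}\gamma_n$. So $S(F_0^n)$ converges in $\iota+C_b(\R;H^s)$ to a limit $S(F_0)$, and for $n\ge0$
\[
\|S(F_0)-S(F_0^n)\|_{L^\infty_tH^s}^2\ls\sum_{j\ge n}\gamma_j^2 .
\]
The limit is a solution as in (ii), and \eqref{lip} extends to it. The tails on the right are uniformly small along any sequence of data converging in $H^s$. For fixed $n$, the map $F_0\mapsto S(F_0^n)$ is continuous into $\iota+C_b(\R;H^s)$, by interpolation between \eqref{lip} and \eqref{m2}. Therefore $S$ is continuous.

For uniqueness of the extension, note that the approximations $F_0^n$ lie in $\cD(C\eps)$, and that the whole argument applies on that larger set. By \eqref{lip}, $S(F_0)$ is the limit of the solutions for any sequence of smooth data in $\cD(C\eps)$ converging to $F_0$. It is in this sense that the extension is unique. This completes the proof of Theorem~\ref{main}. \qed

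\begin{thebibliography}{99}
\bibitem{BIKT} I. Bejenaru, A. Ionescu, C. Kenig and D. Tataru, \emph{Global Schr\"odinger maps in dimensions $d\ge2$: small data in the critical Sobolev spaces}, Ann. of Math. 173 (2011).
\bibitem{BS} J. Bona and R. Smith, \emph{The initial-value problem for the Korteweg--de Vries equation}, Philos. Trans. Roy. Soc. London A 278 (1975).
\bibitem{CLMS} R. Coifman, P.-L. Lions, Y. Meyer and S. Semmes, \emph{Compensated compactness and Hardy spaces}, J. Math. Pures Appl. 72 (1993).
\bibitem{CGT} J. Colliander, M. Grillakis and N. Tzirakis, \emph{Tensor products and correlation estimates with applications to nonlinear Schr\"odinger equations}, Comm. Pure Appl. Math. 62 (2009).
\bibitem{CKSTT} J. Colliander, M. Keel, G. Staffilani, H. Takaoka and T. Tao, \emph{Global existence and scattering for rough solutions of a nonlinear Schr\"odinger equation on $\R^3$}, Comm. Pure Appl. Math. 57 (2004).
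\bibitem{HV} S. Haller and C. Vizman, \emph{Non-linear Grassmannians as coadjoint orbits}, Math. Ann. 329 (2004).
\bibitem{Ham} R. Hamilton, \emph{Three-manifolds with positive Ricci curvature}, J. Differential Geom. 17 (1982).
\bibitem{HLT} J. Huang, Z. Li and D. Tataru, \emph{Global regularity of skew mean curvature flow for small data in $d\ge4$ dimensions}, Int. Math. Res. Not. (2024), 3748--3798.
\bibitem{HT1} J. Huang and D. Tataru, \emph{Local well-posedness of skew mean curvature flow for small data in $d\ge4$ dimensions}, Comm. Math. Phys. 389 (2022), 1569--1645.
\bibitem{HT2} J. Huang and D. Tataru, \emph{Local well-posedness of the skew mean curvature flow for small data in $d\ge2$ dimensions}, Arch. Ration. Mech. Anal. 248 (2024), no. 10.
\bibitem{HT3} J. Huang and D. Tataru, \emph{Local well-posedness of the skew mean curvature flow for large data}, arXiv:2512.21634.
\bibitem{IT} M. Ifrim and D. Tataru, \emph{Global solutions for cubic quasilinear Schr\"odinger flows in two and higher dimensions}, arXiv:2404.09970.
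\bibitem{Je} R. Jerrard, \emph{Vortex filament dynamics for Gross--Pitaevsky type equations}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) 1 (2002).
\bibitem{Kh} B. Khesin, \emph{Symplectic structures and dynamics on vortex membranes}, Mosc. Math. J. 12 (2012).
\bibitem{LSZZ} N.-A. Lai, J. Shao, Z. Zhang and Y. Zhou, \emph{Global well-posedness in the critical Besov space of the skew mean curvature flow in $\R^d$: $d\ge5$}, arXiv:2505.03609.
\bibitem{Li1} Z. Li, \emph{Global transversal stability of Euclidean planes under skew mean curvature flow evolutions}, arXiv:2007.07007.
\bibitem{Li2} Z. Li, \emph{Global and local theory of skew mean curvature flows}, arXiv:2010.14011.
\bibitem{MS} S. M\"uller and V. \v Sver\'ak, \emph{On surfaces of finite total curvature}, J. Differential Geom. 42 (1995).
\bibitem{PV} F. Planchon and L. Vega, \emph{Bilinear virial identities and applications}, Ann. Sci. \'Ec. Norm. Sup\'er. 42 (2009).
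\bibitem{SZZ} J. Shao, Z. Zhang and Y. Zhou, \emph{Global well-posedness in the critical Besov space of the skew mean curvature flow in $\R^d$: $d\ge3$}, arXiv:2611.39286.
\bibitem{Sh} B. Shashikanth, \emph{Vortex dynamics in $\R^4$}, J. Math. Phys. 53 (2012).
\bibitem{So} C. Song, \emph{Local existence and uniqueness of skew mean curvature flow}, arXiv:1904.03822.
\bibitem{SS} C. Song and J. Sun, \emph{Skew mean curvature flow}, arXiv:1502.04525.
\bibitem{Tao} T. Tao, \emph{Global regularity of wave maps II. Small energy in two dimensions}, Comm. Math. Phys. 224 (2001).
\bibitem{Tay} M. Taylor, \emph{Partial Differential Equations III: Nonlinear Equations}, Springer.
\bibitem{We} H. Wente, \emph{An existence theorem for surfaces of constant mean curvature}, J. Math. Anal. Appl. 26 (1969).
\end{thebibliography}
\end{document}
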